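# Optimal learning in an arbitrary class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study supervised learning with a smooth, strongly convex and Lipschitz loss, when the benchmark is an arbitrary bounded class and no model is assumed for the response. For every class, and every design distribution known up to a bounded density ratio, we determine the minimax excess risk up to constant factors in the risk and in the sample size. The rate does not depend on the loss. It is the sum of the local entropy rate of well-specified estimation and a width that measures the cost of misspecification. It is attained both in expectation and in deviation. We deduce a necessary and sufficient condition for a penalty to be the remainder of a sharp oracle inequality. We also obtain the distribution-free rate of every class when $n^2$ unlabeled points are available.

*Keywords:* learning theory, aggregation, oracle inequalities, minimax rates, misspecified models.

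## 1. Introduction and main results

Let $(X_1,Y_1),\dots,(X_n,Y_n)$ be independent copies of a pair $(X,Y)$ with law $P$ on $\mathcal X\times\mathcal Y$. A predictor $g:\mathcal X\to[-1,1]$ has risk $R(g)=\mathbb E\,\ell(Y,g(X))$. Let $\mathcal F$ be a nonempty class of measurable functions with values in $[-1/2,1/2]$. We look for a possibly randomized procedure $\hat f$ with small *excess risk* $R(\hat f)-\inf_{f\in\mathcal F}R(f)$. The class need not be finite or convex, and $\hat f$ need not belong to it.

When $\mathcal F$ has $M$ elements, this is model selection aggregation [19]. Tsybakov [24] showed that the optimal rate for the worst dictionary is $(\log M)/n$. Procedures that attain it in deviation were found in [1, 12]. Lecué and Rigollet [14] proved that $Q$-aggregation [23, 5] does so for every strongly convex Lipschitz loss and every prior. See [8] for recent work on exponential weights.

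These results concern the worst class of a given size. The underlying question is the optimal rate for a *given* class. For well-specified regression, the answer is a fixed point of the local entropy, by the theory of Le Cam and Birgé [11, 4, 26, 17, 21]. Without a model for the response, the general upper bounds involve entropy integrals [22], offset Rademacher averages [15] or local Gaussian widths [13, 3], while the general lower bounds still come from local entropy. The two do not match. Rakhlin, Sridharan and Tsybakov [22] showed that misspecification is free for entropy exponents $p<2$, and that it can have a polynomial cost for $p>2$. To our knowledge, no published result determines this cost for an arbitrary class.

We determine it under the following conditions on the loss. Since only differences of risks matter, we assume that $\ell(y,0)=0$.

**Assumption 1.** There are $L,c_\ell,\Lambda>0$ such that, for every $y$, the function $\ell(y,\cdot)$ is differentiable on $[-1,1]$, $|\ell'|\le L$, and
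$$c_\ell(v-u)\le \ell'(y,v)-\ell'(y,u)\le\Lambda(v-u),\qquad u<v .$$

**Assumption 2.** There are $y_+,y_-\in\mathcal Y$ and $c_0>0$ such that $-\ell'(y_+,v)\ge c_0$ and $\ell'(y_-,v)\ge c_0$ for $|v|\le1/2$.

Assumption 1 is that of [14], with smoothness added. Assumption 2 says that the labels can pull a prediction in both directions, and is used only for lower bounds. Both hold for the squared loss with $\mathcal Y=[-1,1]$ and for the logistic loss.

Fix a probability measure $\mu$ on $\mathcal X$ and $\kappa\ge1$. Let $\mathcal P$ be the set of laws under which $X$ has a density between $1/\kappa$ and $\kappa$ with respect to $\mu$. The law of $Y$ given $X$ is arbitrary. Procedures may depend on $\mu$ and $\kappa$, and we set
$$\Delta_n(\mathcal F)=\inf_{\hat f}\sup_{P\in\mathcal P}\Big\{\mathbb E R(\hat f)-\inf_{f\in\mathcal F}R(f)\Big\}.$$
Norms and inner products are those of $L_2(\mu)$, and $B(r)$ is the closed ball of radius $r$ centered at $0$.

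Two quantities enter the rate. The first is classical. Let $N(\rho)$ be the supremum, over $f\in\mathcal F$, of the number of points of $\mathcal F\cap(f+B(\rho))$ that can be chosen with mutual distances larger than $\rho/2$. For $t\ge1$, put
$$r_t=t^{-1/2}\vee\sup\{\rho>0:\log N(\rho)\ge t\rho^2\}.$$

For the second, call *prior* a finitely supported probability measure $\Pi$ on the measurable functions bounded by $1$. With $\theta,\theta'$ independent of law $\Pi$, let
$$\mathcal E_t(\Pi)=\mathbb E\,e^{t\langle\theta,\theta'\rangle}\ge1 .$$
For a bounded set $A\subset L_2(\mu)$ containing $0$, write $h_A(\theta)=\sup_{u\in A}\langle\theta,u\rangle$ and define
$$W_t(A)=\sup_\Pi\Big\{\mathbb E\,h_A(\theta)-\frac1t\log\mathcal E_t(\Pi)\Big\}.\tag{1.1}$$
Think of $\theta$ as the negative gradient of the risk. The first term is then what the benchmark gains by moving within $A$. The second term is Ingster's bound [9] on how visible $\theta$ is in $t$ observations. Finally, let
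$$\psi_t(\mathcal F)=r_t^2+\sup_{f\in\mathcal F}W_t\big((\mathcal F-f)\cap B(r_t)\big).\tag{1.2}$$

Throughout, Assumptions 1 and 2 hold, and $C$ denotes constants that depend only on $L,c_\ell,\Lambda,c_0$ and $\kappa$.

**Theorem A.** *The following holds for every $\mathcal F$ and every $\mu$.*

*(i) If $t\ge1$ and $n\ge Ct$, there is a procedure $\hat f$ such that, for every $P\in\mathcal P$ and $x>0$, with probability at least $1-e^{-x}$,*
$$R(\hat f)\le\inf_{f\in\mathcal F}R(f)+C\Big(\psi_t(\mathcal F)+\frac xn\Big).$$
*In particular, $\Delta_n(\mathcal F)\le C\psi_t(\mathcal F)$.*

*(ii) If $t\ge Cn$, then $\psi_t(\mathcal F)\le C(\Delta_n(\mathcal F)+1/t)$.*

Thus $\psi_n(\mathcal F)$ is the optimal rate, and all losses satisfying the two assumptions are equally hard on every class. For convex $\mathcal F$, no change of sample size is needed: $\Delta_n+1/n\asymp\psi_n$.

The width (1.1) cannot be replaced by a classical complexity. Section 5 gives two dictionaries with the same cardinality, and with entropies and Gaussian widths of the same order, whose optimal rates are $n^{-2/3}$ and $n^{-1/2}$. For the first of them and the squared loss, every procedure with values in the convex hull is suboptimal by a polynomial factor.

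In [14], the remainder may vary over the dictionary, through a prior. The next result describes all remainders that are possible. Given $\mathrm{pen}:\mathcal F\to[0,\infty)$, write $\mathcal F_u=\{f\in\mathcal F:\mathrm{pen}(f)\le u\}$. Conditions on $\mathcal F_u$ are imposed only when this set is nonempty.

**Theorem B.** *(i) Let $t,D\ge1$ and assume that $\psi_t(\mathcal F_u)\le D(u+1/t)$ for all $u\ge0$. If $n\ge Ct$, there is a procedure such that, for every $P\in\mathcal P$ and $x>0$, with probability at least $1-e^{-x}$,*
$$R(\hat f)\le\inf_{f\in\mathcal F}\Big[R(f)+CD\Big(\mathrm{pen}(f)+\frac1t\Big)\Big]+\frac{Cx}n .$$

*(ii) Conversely, assume that a procedure based on $n$ observations satisfies $\mathbb ER(\hat f)\le\inf_{f}[R(f)+\mathrm{pen}(f)]$ for all $P\in\mathcal P$. Then $\psi_t(\mathcal F_u)\le C(u+1/t)$ for all $u\ge0$ and $t\ge Cn$.*

Unlabeled data can replace all knowledge of the design. Let $\psi_t^*(\mathcal F)$ be the supremum of (1.2) over $\mu$. Let $\Delta_n^*(\mathcal F)$ be the minimax expected excess risk over *all* laws $P$, for procedures that also receive $n^2$ independent copies of $X$. We take $\mathcal X$ countable here only to avoid questions of measurability.

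**Theorem C.** *For every class on a countable set, $\Delta_n^*(\mathcal F)\le C\psi_t^*(\mathcal F)$ if $1\le t\le n/C$, and $\psi_t^*(\mathcal F)\le C(\Delta_n^*(\mathcal F)+1/t)$ if $t\ge Cn$.*

The procedure behind Theorem A has three steps. It first applies a variant of $Q$-aggregation to a net of $\mathcal F$; aggregation over a net is also the starting point of [22]. It then takes a small step along an estimate of the negative gradient, which may leave the convex hull of $\mathcal F$. Finally, it aggregates randomly perturbed copies of this step. The second step is related to the equivalence between learning and refutation [25, 10], with the difference that we can afford to lose only constant factors.

The results have three limitations. The procedure comes from a minimax theorem and is not efficient. Smoothness of the loss cannot be dropped, as Section 5 shows. We do not characterize the distribution-free rate without unlabeled data.

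## 2. Preliminaries to the proof of Theorem A

We begin with a variant of $Q$-aggregation whose oracle inequality has a negative quadratic term. Let $R_k$ be the empirical risk on $k$ observations, and put
$$\nu=\frac{c_\ell}{3\kappa},\qquad\lambda_0=\min\Big\{\frac1{4L},\frac{\nu}{4\kappa L^2}\Big\}.$$
Take predictors $g_1,\dots,g_M$ and penalties $p_1,\dots,p_M\ge0$. For $\alpha$ in the simplex, set $g_\alpha=\sum_j\alpha_jg_j$ and $V(\alpha)=\sum_j\alpha_j\|g_j-g_\alpha\|^2$. Let $\hat\alpha$ minimize
$$J(\alpha)=\sum_j\alpha_j\big(R_k(g_j)+p_j\big)-\nu V(\alpha),$$
and let $\hat g=g_{\hat\alpha}$.

**Proposition 1.** *For every $P\in\mathcal P$, $i\le M$ and $x>0$, with probability at least $1-e^{-x}$,*
$$R(\hat g)\le R(g_i)+p_i-\frac\nu2\|\hat g-g_i\|^2+\frac{x+\log S_i}{\lambda_0k},$$
*where $S_i=\sum_j\exp\{-\lambda_0k(p_j+\frac\nu4\|g_j-g_i\|^2)\}$.*

*Proof.* The function $J(\alpha)-\nu\|g_\alpha\|^2$ is linear. Optimality of $\hat\alpha$ therefore gives
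$$J(\hat\alpha)+\nu\|\hat g-g_i\|^2\le R_k(g_i)+p_i .$$
Define
$$Z=\max_j\Big\{(R-R_k)(g_j)-(R-R_k)(g_i)-p_j-\frac\nu2\|g_j-g_i\|^2\Big\}.$$
Since $\sum_j\hat\alpha_j\|g_j-g_i\|^2=V(\hat\alpha)+\|\hat g-g_i\|^2$, we obtain
$$\sum_j\hat\alpha_jR(g_j)\le R(g_i)+p_i+\frac{3\nu}2V(\hat\alpha)-\frac\nu2\|\hat g-g_i\|^2+Z .$$
By strong convexity, as in [14, Proposition 2], the left side is at least $R(\hat g)+\frac{c_\ell}{2\kappa}V(\hat\alpha)$. The terms in $V(\hat\alpha)$ cancel.

The variable $U=\ell(Y,g_i(X))-\ell(Y,g_j(X))$ satisfies $|U|\le2L$ and $\mathbb EU^2\le\kappa L^2\|g_j-g_i\|^2$. Using $e^u\le1+u+u^2$ for $|u|\le1$, we get
$$\mathbb Ee^{\lambda_0(U-\mathbb EU)}\le\exp\big(\lambda_0\nu\|g_j-g_i\|^2/4\big).$$
Hence $\mathbb Ee^{\lambda_0kZ}\le S_i$, and Markov's inequality concludes. ∎

Fix $t\ge1$ and write $r=r_t$. Let $\mathcal N$ be a maximal subset of $\mathcal F$ with mutual distances larger than $r$.

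**Proposition 2.** *The set $\mathcal N$ is finite, and $\sum_{v\in\mathcal N}e^{-6t\|v-w\|^2}\le2$ for every $w\in\mathcal N$.*

*Proof.* Let $n_j$ be the largest number of points of $\mathcal N$ in a ball of radius $2^jr$ centered in $\mathcal F$. Then $n_1\le N(2r)$. Covering by a maximal packing gives $n_j\le N(2^jr)\,n_{j-1}$ for $j\ge2$. By the definition of $r$, it follows that $\log n_j\le\frac43\,4^jtr^2$. Since $\mathcal F$ is bounded, $\mathcal N$ is finite.

The points at a distance in $(2^{j-1}r,2^jr]$ from $w$ contribute at most $\exp(-4^jtr^2/6)\le\exp(-4^j/6)$ to the sum. These bounds add up to less than $1$ over $j\ge1$. ∎

We next relate $W_t$ to an auxiliary Gaussian experiment. Given a prior $\Pi$, let $\xi$ be a standard Gaussian vector in a finite-dimensional space containing its support. Let $\mathsf K_t(\Pi)$ be the Kullback–Leibler divergence between the laws of $\sqrt t\,\theta+\xi$ and $\xi$. The $\chi^2$ divergence between these laws is $\mathcal E_t(\Pi)-1$, so that
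$$\mathsf K_t(\Pi)\le\log\mathcal E_t(\Pi).\tag{2.1}$$
We shall use the variational inequality
$$\mathbb E_QT\le\mathrm{KL}(Q\|Q')+\log\mathbb E_{Q'}e^T.\tag{2.2}$$
The next proposition is a converse to (2.1). Its proof uses the Gaussian norm on entire functions studied by Bargmann [2].

**Proposition 3.** *If $\Pi$ is supported in a finite set $S$, then $\mathsf K_{2t}(\Pi)\ge\min_{\Pi'}\log\mathcal E_t(\Pi')$, where the minimum is over priors supported in $S$.*

*Proof.* Identify the span of $S$ with $\mathbb R^d$. Let $\Pi'$ be a minimizer and $E=\mathcal E_t(\Pi')$. Define the entire function
$$G(z)=\int e^{t\sum_jz_j\theta'_j}\,d\Pi'(\theta'),\qquad z\in\mathbb C^d .$$
The first-order condition for $\Pi'$ states that $G\ge E$ on $S$.

Let $Z=(\xi+i\xi')/\sqrt{2t}$, where $\xi'$ is an independent copy of $\xi$. Then
$$\mathbb E|G(Z)|^2=\iint\exp\Big\{\frac t4\big(\|\theta+\theta'\|^2-\|\theta-\theta'\|^2\big)\Big\}d\Pi'(\theta)\,d\Pi'(\theta')=E .$$
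For fixed $\theta\in S$ and $z$, the function $\omega\mapsto\log|G(\theta+\omega z)|$ is subharmonic on $\mathbb C$. The law of $Z$ is invariant under multiplication by complex numbers of modulus one, and the positive part of $\log|G(\theta+Z)|$ is integrable. The sub-mean inequality thus yields
$$\mathbb E\log|G(\theta+Z)|^2\ge2\log G(\theta)\ge2\log E .$$
When $\theta\sim\Pi$, the divergence between the laws of $\theta+Z$ and $Z$ is $\mathsf K_{2t}(\Pi)$. Applying (2.2) with $T=\log|G|^2$ gives $\mathsf K_{2t}(\Pi)\ge2\log E-\log E$. ∎

In what follows, $H$ denotes Shannon entropy.

**Proposition 4.** *Let $\theta\sim\Pi$, let $I$ be a random index with finitely many values, and let $A_i$ be bounded sets containing $0$, with $W_t(A_i)\le W$ for all $i$. Then*
$$\mathbb E\,h_{A_I}(\theta)\le\frac2t\big(\mathsf K_{2t}(\Pi)+H(I)\big)+2W+\frac3t .$$

*Proof.* Let $D=\lfloor t\,h_{A_I}(\theta)\rfloor\ge0$, and let $\Pi_{i,d}$ be the law of $\theta$ given $(I,D)=(i,d)$. On its support, $h_{A_i}\ge d/t$. By (1.1), every prior $\Pi'$ on that support satisfies $\log\mathcal E_t(\Pi')\ge d-tW$. Proposition 3 then gives $\mathsf K_{2t}(\Pi_{i,d})\ge d-tW$.

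The difference $\mathbb E\,\mathsf K_{2t}(\Pi_{I,D})-\mathsf K_{2t}(\Pi)$ is the mutual information between $(I,D)$ and the Gaussian observation. It is at most $H(I)+H(D)$. Comparison with a geometric law gives $H(D)\le\mathbb ED/2+1$. Therefore
$$\mathbb ED/2\le\mathsf K_{2t}(\Pi)+H(I)+tW+1 .$$
It remains to use $t\,h_{A_I}(\theta)\le D+1$. ∎

We now return to samples. Let $P_0$ be the product of $\mu$ and the uniform law on $\{-1,1\}$. Let $\mathcal Q$ be the set of probability densities $q\le2\kappa$ with respect to $P_0$, and put
$$\theta_q(x)=\frac{q(x,1)-q(x,-1)}{2\kappa}\in[-1,1],\qquad\tilde q=\frac{1+q}2 .$$
A sample $Z$ of size $k$ from $q$ is turned into a sample $\tilde Z$ from $\tilde q$ by replacing each observation, independently with probability $1/2$, by a fresh draw from $P_0$.

The next result compares $\tilde Z$ with the Gaussian experiment. It is in the spirit of the comparisons with erasure channels in [20], and is proved by interpolation.

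**Proposition 5.** *Let $q$ have a finitely supported law on $\mathcal Q$, and let $\Pi$ be the law of $\theta=\theta_q$. Put $G_k=\mathbb E\|\mathbb E[\theta\mid\tilde Z]\|^2$. If $k\ge12s$, then $\mathsf K_s(\Pi)\le\frac s2(G_k+2/k)$.*

*Proof.* Let $Y_s=s\theta+B_s$, where $B$ is a Brownian motion in the span of the support of $\Pi$. Suppose that we observe $Y_s$ and a Poisson$(u)$ number of draws from $\tilde q$. Let $\Gamma(u,s)$ be the expected squared norm of the posterior mean of $\theta$, and write $\operatorname{cov}$ for posterior covariances. The standard filtering identities (see [7]) are
$$\mathsf K_s(\Pi)=\frac12\int_0^s\Gamma(0,s')\,ds',\qquad\partial_s\Gamma=\mathbb E\iint\operatorname{cov}(\theta(x),\theta(x'))^2\,d\mu(x)\,d\mu(x').$$
The derivative in $u$ is the expected gain from one more draw. With $\bar q$ the posterior mean of $\tilde q$, Bayes' formula gives
$$\partial_u\Gamma=\mathbb E\iint\frac{\operatorname{cov}(\theta(x),\tilde q(z))^2}{\bar q(z)}\,dP_0(z)\,d\mu(x).$$
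Both expressions involve the same posterior. The function $\Gamma$ is continuously differentiable, being a Poisson mixture of functions of $s$ that are bounded by $1$ together with their derivatives.

We have $\bar q\le3\kappa/2$ and $\tilde q(x',1)-\tilde q(x',-1)=\kappa\theta(x')$. The inequality $(c_+^2+c_-^2)/2\ge(c_+-c_-)^2/4$ then shows that $\partial_u\Gamma\ge\partial_s\Gamma/6$. Integrating along a segment gives $\Gamma(u,0)\ge\Gamma(0,u/6)$.

By Chebyshev's inequality, a Poisson$(k/2)$ variable exceeds $k$ with probability at most $2/k$. Hence
$$G_k+2/k\ge\Gamma(k/2,0)\ge\Gamma(0,k/12).$$
The claim follows because $\Gamma(0,\cdot)$ is nondecreasing. ∎

Our last tool turns a bound in expectation into a bound in deviation. It rests on the reverse hypercontractivity of Mossel, Oleszkiewicz and Sen [18], in the limiting form also used in [16]. We include a proof of the case we need.

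**Proposition 6.** *Let $q\in\mathcal Q$ and let $\Xi$ be a bounded measurable function of $\tilde Z$. For all $\lambda,x>0$, with probability at least $1-e^{-x}$,*
$$-\frac1\lambda\log\mathbb E\big[e^{-\lambda\Xi}\mid Z\big]\le\mathbb E\Xi+\frac{2\kappa x}\lambda .$$

*Proof.* Let $Q=qP_0$, $\beta=1/(2\kappa)$ and $\rho=1/(1+\beta)$. Let $T$ be the Markov operator that keeps each coordinate with probability $\rho$ and otherwise redraws it from $Q$. We claim that, under $Q^{\otimes k}$ and for $u$ bounded away from $0$ and $\infty$,
$$\mathbb E(Tu)^{-\beta}\le\exp(-\beta\,\mathbb E\log u).\tag{2.3}$$
For $k=1$, we may assume $\mathbb Eu=1$, so that $Tu=y:=\rho u+1-\rho$. Pointwise,
$$y^{-\beta}\le1-\beta\log u+\beta(1-\rho)(u-1).$$
Indeed, the right side minus the left side vanishes at $u=1$ and has derivative $\beta(1-\rho+\rho y^{-1/\rho}-1/u)$. For $u\ge1$ this is nonnegative, because $1-\rho+\rho y^{-1/\rho}\ge1/y\ge1/u$. For $u\le1$ it is nonpositive, because $y\ge u^\rho$. Taking expectations proves (2.3) for $k=1$.

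For general $k$, let $\mathbb E_k$ integrate the last coordinate and let $T'$ act on the others. Hölder's inequality gives $\exp\mathbb E_k\log T'u\ge T'\exp\mathbb E_k\log u$, and (2.3) follows by induction.

Since $q\le2\kappa$, we can write $P_0=\beta Q+(1-\beta)Q'$ with $Q'$ a probability measure. The passage from $Z$ to $\tilde Z$ is therefore $T$, followed by the replacement of each coordinate by a draw from $Q'$ with probability $(1-\beta)/2$. Thus $\mathbb E[e^{-\lambda\Xi}\mid Z]=Tu(Z)$, where $\mathbb E\log u\ge-\lambda\mathbb E\Xi$ by Jensen's inequality. Now apply (2.3) and Markov's inequality. ∎

## 3. Proof of Theorem A

Keep $t$, $r$ and $\mathcal N$ as in Section 2. Write $\psi=\psi_t(\mathcal F)\ge1/t$ and $A_w=(\mathcal F-w)\cap B(r)$. Fix
$$a=\min\Big\{\frac14,\frac L{2\Lambda}\Big\},\qquad\zeta=\frac{\nu}{16\kappa L}.$$
For $w_0\in\mathcal N$, define
$$\varphi_{w_0}(\theta)=\max_{w\in\mathcal N}\big\{h_{A_w}(\theta)-\zeta\|w-w_0\|^2\big\}.$$
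The main step is the construction of a direction that gains as much as the best local move within the class.

**Proposition 7.** *If $k\ge Ct$, then for every $w_0\in\mathcal N$ there is an estimator $g=g(\tilde Z)$ with $|g|\le1$ such that, for all $q\in\mathcal Q$,*
$$\varphi_{w_0}(\theta_q)-a\,\mathbb E\big[2\langle\theta_q,g\rangle-\|g\|^2\big]\le C\psi .\tag{3.1}$$

*Proof.* The estimators bounded by $1$ form a weakly compact convex subset of $L_2(P_0^{\otimes k}\otimes\mu)$. For each $q$, the left side of (3.1) is convex and continuous in $g$, hence weakly lower semicontinuous. By the minimax theorem [6], it suffices to find, for each finitely supported law of $q$, an estimator that satisfies (3.1) on average.

Take the posterior mean of $\theta=\theta_q$. For this choice, the bracket in (3.1) has average $G_k$. Let $I\in\mathcal N$ attain the maximum in $\varphi_{w_0}(\theta)$. Comparing the law of $I$ with the weights of Proposition 2 gives
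$$H(I)\le6t\,\mathbb E\|I-w_0\|^2+\log2 .$$
Put $b=a/2$ and $\tau=t\max\{1,12/(b\zeta)\}$. By Jensen's inequality, $s^{-1}\log\mathcal E_s$ is nondecreasing in $s$. Hence $W_\tau(A_w)\le W_t(A_w)\le\psi$.

Apply Proposition 4 to $b\theta$, with $\tau$ in place of $t$. The divergence that appears is $\mathsf K_{2\tau b^2}(\Pi)$. By Proposition 5, it is at most $\tau b^2(G_k+2/k)$ when $k\ge24\tau b^2$. Dividing by $b$, we get
$$\mathbb E\,h_{A_I}(\theta)\le a\Big(G_k+\frac2k\Big)+\frac{12t}{b\tau}\,\mathbb E\|I-w_0\|^2+\frac{2\psi+5/\tau}b .$$
Since $12t/(b\tau)\le\zeta$, this shows that $\mathbb E\varphi_{w_0}(\theta)-aG_k\le C\psi$. ∎

We now prove part (i). Let $p$ be the density of $X$, and let $\nabla(g)=p\cdot\mathbb E[\ell'(Y,g(X))\mid X=\cdot\,]$ be the gradient of the risk in $L_2(\mu)$. Assumption 1 gives $\|\nabla(g)-\nabla(g')\|\le\kappa\Lambda\|g-g'\|$ and
$$\frac{c_\ell}{2\kappa}\|g'-g\|^2\le R(g')-R(g)-\langle\nabla(g),g'-g\rangle\le\frac{\kappa\Lambda}2\|g'-g\|^2.\tag{3.2}$$
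Split the sample into three blocks of size $k=\lfloor n/3\rfloor$. Choose $f\in\mathcal F$ with $R(f)\le\inf_{\mathcal F}R+1/n$, and $w\in\mathcal N$ with $\|f-w\|\le r$. As excess risks are at most $2L$, we may assume $x\le n$.

*First block.* Let $m$ be the aggregate of Proposition 1 for the dictionary $\mathcal N$, with zero penalties. Then $|m|\le1/2$. When $\lambda_0k\nu/4\ge6t$, Proposition 2 bounds the sums $S_i$ by $2$. So, with probability at least $1-e^{-x}$,
$$R(m)\le R(w)-\frac\nu2\|m-w\|^2+\frac{x+1}{\lambda_0k}.$$
Put $\theta=-\nabla(m)/(\kappa L)$. By convexity and the Lipschitz bound on the gradient,
$$R(w)\le R(f)-\langle\nabla(w),f-w\rangle\le R(f)+\kappa L\,h_{A_w}(\theta)+\kappa\Lambda r\|m-w\|.$$
The last term is at most $\frac\nu4\|m-w\|^2+Cr^2$. Let $w_0$ be a point of $\mathcal N$ nearest to $m$, so that $\|w-w_0\|\le2\|m-w\|$. By the choice of $\zeta$, the last two displays give
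$$R(m)\le R(f)+\kappa L\,\varphi_{w_0}(\theta)+C(\psi+x/n).\tag{3.3}$$

*Second block.* Condition on the first block. For each observation, draw a sign $\varepsilon_i$ with conditional mean $-\ell'(Y_i,m(X_i))/L$. The pairs $(X_i,\varepsilon_i)$ form a sample $Z$ from a density $q\in\mathcal Q$ with $\theta_q=\theta$.

Let $g$ be the estimator of Proposition 7 for $w_0$. The predictor $m+2ag(\tilde Z)$ takes values in $[-1,1]$. By (3.2) and $2\Lambda a\le L$, its risk $\Xi$ satisfies
$$\Xi\le R(m)-\kappa La\big(2\langle\theta,g\rangle-\|g\|^2\big).$$
On the event (3.3), inequality (3.1) therefore gives $\mathbb E\Xi\le R(f)+C(\psi+x/n)$.

Set $\lambda=\lambda_0k/4$ and $U=\mathbb E[e^{-\lambda\Xi}\mid Z]$. By Proposition 6, outside a further event of probability $e^{-x}$,
$$-\lambda^{-1}\log U\le R(f)+C(\psi+x/n).\tag{3.4}$$

*Third block.* Given $Z$, generate $M=\lceil(1+n)e^{4\lambda L}\rceil$ independent versions of $\tilde Z$. Let $g_1,\dots,g_M$ be the corresponding predictors $m+2ag(\tilde Z)$. Conditionally on $Z$, the variables $V_j=e^{-\lambda R(g_j)}/U$ are independent and identically distributed, with mean $1$ and $V_j\le e^{2\lambda L}$. Hence
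$$\sum_{j\le M}\mathbb P\big((1+x)V_j^2\ge j\mid Z\big)=\mathbb E\big[\lfloor(1+x)V_1^2\rfloor\mid Z\big]\ge x .$$
With probability at least $1-e^{-x}$, one of these independent events occurs. For the corresponding index $j$,
$$R(g_j)+\frac{\log j}{2\lambda}\le-\frac{\log U}\lambda+\frac{\log(1+x)}{2\lambda}.\tag{3.5}$$
Let $\hat f$ be the aggregate of Proposition 1 for $g_1,\dots,g_M$, computed on the third block with penalties $p_j=\log(2j^2)/(4\lambda)$. The sums $S_i$ are at most $1$, and the index in (3.5) does not depend on the third block.

Combining Proposition 1 with (3.4) and (3.5), we obtain $R(\hat f)\le R(f)+C(\psi+x/n)$ with probability at least $1-4e^{-x}$. Replacing $x$ by $x+\log4$ proves the deviation bound. The procedure does not depend on $x$, so integration gives the bound in expectation.

We turn to part (ii). Take $X\sim\mu$ and $Y\in\{y_+,y_-\}$, so that (3.2) holds with $\kappa=1$. On $[-1/2,1/2]$, put
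$$u_-=\ell'(y_-,\cdot),\qquad u_+=-\ell'(y_+,\cdot),\qquad\eta=\frac{u_-}{u_-+u_+}.$$
The functions $u_\pm$ take values in $[c_0,L]$. The function $\eta$ is Lipschitz and takes values in $[c_0/(2L),1-c_0/(2L)]$.

For $f\in\mathcal F$, let $P_f$ be defined by $\mathbb P(Y=y_+\mid X)=\eta(f(X))$. Under $P_f$ we have $\nabla(f)=0$, so $R(g)-R(f)\ge\frac{c_\ell}2\|g-f\|^2$. In particular, $\Delta_n\ge0$. Also, $\mathrm{KL}(P_f\|P_{f'})\le C_1\|f-f'\|^2$ for a constant $C_1$.

Assume that $t\ge6C_1n$ and $r>t^{-1/2}$. There is $\rho>\max\{t^{-1/2},r/2\}$ for which a ball of radius $\rho$ centered in $\mathcal F$ contains $N\ge e^{t\rho^2}$ points of $\mathcal F$ at mutual distances larger than $\rho/2$. In particular, $N\ge3$. By Fano's inequality, any test between the corresponding laws has average error probability at least
$$1-\frac16-\frac{\log2}{\log3}>\frac15 .$$
Hence $\Delta_n\ge\frac{c_\ell}{10}(\rho/4)^2$. In all cases,
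$$r^2\le C\Delta_n+1/t.\tag{3.6}$$

It remains to bound the width. Fix $f\in\mathcal F$ and a prior $\Pi$, and let
$$\delta=\min\Big\{\frac{c_0^2}{2L},\frac{c_\ell c_0^2}{2L^2}\Big\}.$$
Draw $\theta\sim\Pi$ and set
$$\mathbb P(Y=y_+\mid X,\theta)=\eta(f(X))+\frac{\delta\,\theta(X)}{(u_-+u_+)(f(X))}.$$
This lies in $[0,1]$, and it gives $\nabla(f)=-\delta\theta$. Let $m_j$ be the posterior mean of $\theta$ after $j$ observations. By (3.2), any procedure satisfies
$$\mathbb E[R(\hat f)-R(f)]\ge-\frac{\delta^2}{2c_\ell}\mathbb E\|m_n\|^2,$$
while $\inf_{\mathcal F}R\le R(f)-\delta h_{A_f}(\theta)+\Lambda r^2/2$. Therefore
$$\Delta_n\ge\delta\,\mathbb E\,h_{A_f}(\theta)-\frac{\Lambda r^2}2-\frac{\delta^2}{2c_\ell}\mathbb E\|m_n\|^2.\tag{3.7}$$

Let $K$ be the Kullback–Leibler divergence between the mixture law of $2n$ observations and $P_f^{\otimes2n}$. The chain rule, Pinsker's inequality and the monotonicity of $\mathbb E\|m_j\|^2$ give
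$$K\ge\frac{\delta^2}{2L^2}\sum_{j<2n}\mathbb E\|m_j\|^2\ge\frac{n\delta^2}{2L^2}\mathbb E\|m_n\|^2 .$$
In the other direction, the $\chi^2$ bound gives
$$K\le\log\mathbb E\Big(1+\delta^2\!\int\!\frac{\theta\theta'}{(u_-u_+)(f)}d\mu\Big)^{2n}\le\log\mathbb E\,e^{k_1(\theta,\theta')},$$
where $k_1(\theta,\theta')=2n\delta^2\int\theta\theta'/(u_-u_+)(f)\,d\mu$.

Put $t'=2n\delta^2/c_0^2\le n$. The kernels $k_1$ and $k_2=t'\langle\cdot,\cdot\rangle-k_1$ are positive semidefinite. So is $e^{k_1}(e^{k_2}-1)$, by Schur's product theorem. For $t\ge n$, it follows that
$$K\le\log\mathcal E_{t'}(\Pi)\le\frac{t'}t\log\mathcal E_t(\Pi).$$
By the choice of $\delta$, the last term of (3.7) is thus at most $(\delta/t)\log\mathcal E_t(\Pi)$. Taking the supremum over $\Pi$ gives $\delta W_t(A_f)\le\Delta_n+\Lambda r^2/2$. Together with (3.6), this proves part (ii). ∎

## 4. Proofs of Theorems B and C

*Proof of Theorem B.* Under the hypothesis of (ii), $\Delta_n(\mathcal F_u)\le u$, and Theorem A(ii) applies.

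For (i), let $u_j=2^j/t$ for $j=1,\dots,j_0$, where $u_{j_0}\ge2L$. On the first $k=\lfloor n/2\rfloor$ observations, apply Theorem A(i) to each $\mathcal F_{u_j}$, using the zero predictor if this set is empty. On the next $k$ observations, aggregate the results by Proposition 1 with $p_j=j/(\lambda_0k)$. Then $S_i\le1$.

Let $f$ attain the infimum in the statement up to $1/n$. If $\mathrm{pen}(f)>2L$, the bound is trivial. Otherwise, let $j$ be the first index with $\mathrm{pen}(f)\le u_j$. Then $u_j\le2(\mathrm{pen}(f)+1/t)$ and $p_j\le Cu_j$. Theorem A for this single index, together with Proposition 1, gives the claim. ∎

*Proof of Theorem C.* When $\mu$ is fixed, unlabeled points are only a source of randomization. The lower bound thus follows from Theorem A(ii).

For the upper bound, let $N=n+n^2+1$. Number the labeled points $1,\dots,n$, then the unlabeled points, and give the point at which we predict the number $N$. Let $\mu_N$ be the empirical law of these $N$ covariates. Draw $I_1,\dots,I_n$ independently and uniformly from $\{1,\dots,N\}$, and rename their distinct values $1,2,\dots$ in order of first appearance. Give the labeled observations with these new indices to the procedure of Theorem A for $\mu_N$ and $\kappa=1$. Return its value at $X_N$.

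For the analysis, reveal all labels and let $P_N$ be the empirical law of the $N$ pairs. Let $\hat g$ be the output of the same procedure on $(X_{I_j},Y_{I_j})_{j\le n}$, which is an independent sample from $P_N$. By exchangeability, our expected risk equals the expected average loss of $\hat g$ over the indices that were not drawn. This average differs from the $P_N$-risk of $\hat g$ by at most $2Ln/N\le2L/n$.

Theorem A bounds the expected excess $P_N$-risk of $\hat g$ by $C\psi_t^*(\mathcal F)$. Finally, the expectation of the smallest $P_N$-risk over $\mathcal F$ is at most $\inf_{\mathcal F}R$. ∎

## 5. Computing the rate

Lower bounds on $W_t$ are obtained by choosing a prior, and upper bounds by choosing a test function in (2.2). Let $\omega(A)$ denote the Gaussian width of $A$.

**Proposition 8.** *Let $0\in A\subset B(r)$. Then $W_t(A)\le\omega(A)/\sqrt t+r^2/2$. If $A$ lies in a subspace of dimension $d$, then also*
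$$W_t(A)\le r^2+(r^4d/t)^{1/3}.$$

*Proof.* Apply (2.1) and (2.2) to the observation $y=\sqrt t\,\theta+\xi$. With $T=\sqrt t\,h_A(y)$, Jensen's inequality and Gaussian concentration give
$$t\,\mathbb Eh_A(\theta)\le\log\mathcal E_t(\Pi)+\sqrt t\,\omega(A)+tr^2/2 .$$
For the second bound, let $\pi$ be the projection on the subspace, and take $T=b(\|\pi y\|^2-d)$ with $0<b\le1/4$. This gives
$$bt\,\mathbb E\|\pi\theta\|^2\le\log\mathcal E_t(\Pi)+2b^2d .$$
Since $h_A(\theta)\le b\|\pi\theta\|^2+r^2/(4b)$, we get $W_t(A)\le r^2/(4b)+2b^2d/t$. Choose $b=\min\{1/4,(r^2t/d)^{1/3}/2\}$. ∎

By the first bound, $\psi_t(\mathcal F)\le C(1+\log|\mathcal F|)/t$ for a finite class. The penalty $\log(1/\pi_j)/t$ attached to prior weights $\pi_j$ has $|\mathcal F_u|\le e^{tu}$. Theorem B thus recovers, in our setting, the form of the oracle inequality of [14].

The second bound applies to any subset of the span of $M$ functions. It gives the rate $r_t^2+(r_t^4M/t)^{1/3}$, whereas the dimension bound on the Gaussian width gives $r_t\sqrt{M/t}$.

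Suppose next that $\mathcal F$ is convex and let $K\ge1$. Contracting a packing toward the center of its ball shows that $N$ is nonincreasing, so $r_{t/K}\le\sqrt K\,r_t$. Replacing $\theta$ by $\theta/\sqrt K$ in (1.1) shows that $W_{t/K}(\sqrt KA)\le KW_t(A)$. Hence $\psi_{t/K}\le K\psi_t$, and Theorem A gives $\Delta_n+1/n\asymp\psi_n$.

We end with the example announced in the introduction. Let $C\ge1$ be the constant of Theorem A, let $n$ be large, and put $d=2\lceil Cn\rceil$ and $\gamma=n^{-1/2}$. Let $\mu$ be uniform on $\{1,\dots,d\}\times\{-1,1\}^d$. Consider the two dictionaries, indexed by $s\in\{-1,1\}^d$,
$$\mathcal F^{(1)}=\{(i,z)\mapsto\gamma s_i\},\qquad\mathcal F^{(2)}=\Big\{(i,z)\mapsto\gamma\prod_{j:s_j=-1}z_j\Big\}.$$
Both have $2^d$ elements, diameter at most $2\gamma$ and Gaussian width of order $\gamma\sqrt d$. Both contain $e^{d/8}$ points at mutual distances larger than $\gamma$; for the first, this is the Gilbert–Varshamov bound. For $n/C\le t\le Cn$, we thus have $2\gamma\le r_t$ and $r_t\asymp\gamma$, so the local sets in (1.2) are the whole translated dictionaries.

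For $\mathcal F^{(1)}$, take $\theta(i,z)=\gamma^{1/3}s_i$ with $s$ uniform. Then $\mathbb Eh_A(\theta)=\gamma^{4/3}$ and
$$\frac1t\log\mathcal E_t=\frac dt\log\cosh\Big(\frac{t\gamma^{2/3}}d\Big)\le\frac{\gamma^{4/3}}2 .$$
Proposition 8 gives an upper bound of the same order.

For $\mathcal F^{(2)}$, take $\theta$ uniform on $\mathcal F^{(2)}/\gamma$. Then $\mathbb Eh_A(\theta)=\gamma(1-2^{-d})$ and $\log\mathcal E_t\le e^t2^{-d}$, while $W_t(A)\le r_t$ always holds. Theorem A therefore yields
$$\Delta_n(\mathcal F^{(1)})\asymp n^{-2/3},\qquad\Delta_n(\mathcal F^{(2)})\asymp n^{-1/2},$$
although the local entropy rate is $1/n$ in both cases.

The dictionary $\mathcal F^{(1)}$ also shows why our procedure must leave the convex hull, and why smoothness is needed. Let $s$ be uniform, and note that at least half of the indices $i$ are absent from the sample. With the squared loss and $Y=s_i$, every procedure with values in $[-\gamma,\gamma]$ has expected excess risk at least $\gamma/2$. With the loss $|y-v|+(y-v)^2$, which is strongly convex and Lipschitz but not smooth, and $Y=\gamma s_i$, every procedure has expected excess risk at least $\gamma/2$.
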